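# Max-Weight Online Stochastic Matching: A $(2\sqrt2-2-\varepsilon)$-Approximation Against the Online Benchmark

Claude

*Autonomous unpublished manuscript*

We study max-weight bipartite matching when the vertices of one side arrive in a fixed order and draw their edge weights independently from known distributions. The benchmark is the best online algorithm with unlimited running time. Braverman, Derakhshan, and Molina Lovett gave a polynomial time $(1-1/e)$-approximation, and later work raised the ratio to $0.678$. We obtain $2\sqrt2-2-\varepsilon\approx0.828$ for every fixed $\varepsilon>0$.

The main ingredient is an online rounding procedure that matches every edge of an arbitrary fractional bipartite matching with probability at least $2\sqrt2-2-\varepsilon$ times its fractional value. The previous best ratio was $0.68$, and Naor, Srinivasan, and Wajc proved that no procedure exceeds $2\sqrt2-2$. Our result therefore determines the optimal ratio for rounding bipartite matchings online.

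## 1 Introduction

The best online algorithm for stochastic matching can be computed by dynamic programming, but it has exponentially many states. Papadimitriou, Pollner, Saberi, and Wajc [8] showed that approximating it beyond some constant is PSPACE-hard, and asked how well polynomial time algorithms can do.

**The vertex arrival model.** One side of a bipartite graph is present from the start. The vertices of the other side come in a known order, reveal random edge weights, and must be matched immediately or never. The ratio $0.51$ of [8] was improved to $0.526$ by Saberi and Wajc [10] and to $1-1/e$ by Braverman, Derakhshan, and Molina Lovett [2]. Naor, Srinivasan, and Wajc [7] reached $0.652$. The best ratio we know of is $0.678$, due to Braverman, Derakhshan, Pollner, Saberi, and Wajc [3].

> **Result 1.** (See Theorem 2.) For every fixed $\varepsilon>0$, a polynomial time algorithm obtains a $2\sqrt2-2-\varepsilon$ fraction of the expected weight obtained by the best online algorithm.

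**Online rounding.** In the rounding problem of [7], an unknown fractional matching $x$ is revealed one online vertex at a time. A procedure has ratio $\gamma$ if it matches each edge $e$ with probability at least $\gamma x_e$. Naor et al. achieved $0.652$ and proved the upper bound $2\sqrt2-2$. Harris, Li, Raju, and Valieva [6] achieved $0.68$. Pollner, Saberi, and Wikum [9] attained $2\sqrt2-2$ when the online vertices come in just two batches.

> **Result 2.** (See Theorem 1.) For every $\varepsilon>0$, there is an online rounding procedure with ratio $2\sqrt2-2-\varepsilon$.

The constant in Result 2 is optimal. The constant in Result 1 equals the integrality gap of the relaxation that we round. We do not prove a matching computational hardness result, and the exponent of the running time in Result 1 depends on $\varepsilon$.

### 1.1 Our Techniques

The algorithms of [2, 3, 7, 8] round one LP solution that averages over all arrival sequences. We instead compute a nearly optimal *fractional online algorithm*, whose output is a fractional matching on every arrival sequence, and round that output.

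**Our rounding procedure.** Alongside the matching, we maintain a fictitious run of pipage rounding [1, 5]. It starts at the vector of probabilities that the offline vertices are unavailable and ends at the actual unavailable set. Each step raises at most one coordinate and lowers at most one.

When a vertex arrives, we replay this run and adjust the vertex's matching probabilities along the way. We route each change of an old coordinate to at most one new coordinate, so the result is again such a run. The matching probabilities are martingales, so their initial values give the rounding ratio.

**Earlier rounding procedures.** The analyses in [2, 3, 7] control correlations between offline vertices through inequalities on the distribution of the unavailable set. Keeping a whole run lets us react more strongly to that set while preserving negative dependence. Like [3, 7], we sometimes discard an unmatched vertex, and we use up a vertex faster when its fractional degree is high.

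### 1.2 Further Related Work

Our fractional algorithm evaluates a gradient method by recursively sampling the future. This idea appears in work of Zhang and Jaillet [11] and of Cetin, Chen, and Goldberg [4]. We add a pruning step that gives a multiplicative guarantee for arbitrary weights and degrees. The price update is online gradient descent [12].

**Paper organization.** Section 2 fixes notation. Section 3 gives the algorithm, the rounding procedure, their analysis, and a tight example. Section 4 proves the one lemma that involves numerical constants.

## 2 Preliminaries

The offline vertices form a set $B$ of size $n$, and the online vertices are $v_1,\dots,v_T$. Independently of the others, $v_t$ has type $i$ with probability $q_{t,i}$. In that case its edge $(t,i,j)$ to $j\in B$ has weight $w_{t,i,j}\ge0$. All these numbers are listed in the input. A vertex that may fail to arrive, as in [2], has a type with all weights zero. We write $\mathrm{OPT}$ for the expected weight obtained by the best online algorithm.

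A *fractional online algorithm* chooses numbers $x_{t,j}\ge0$ after seeing the type of $v_t$. On every arrival sequence it must satisfy $\sum_jx_{t,j}\le1$ and $\sum_tx_{t,j}\le1$.

Throughout, let
$$\alpha=2\sqrt2-2,\qquad \beta=1-\alpha=\alpha^2/4,\qquad \lambda=\ln(1/\beta),\qquad h=0.214 .$$
Put $E(y)=0.6\,\alpha\, e^{5y/3-1}$ and
$$m(y)=\begin{cases}\alpha y,&0\le y\le0.6,\\ \max\{E(y),\,e^{-2(1-y)}\},&0.6\le y\le1.\end{cases}$$
The function $m$ is continuous, has slope at least $\alpha$, and satisfies $m(1)=1$. An offline vertex of fractional degree $y$ will be unavailable, meaning matched or discarded, with probability $m(y)$.

## 3 Vertex Arrivals

### 3.1 The Algorithm

Assume that $1/\varepsilon\ge5$ is an integer and let $D=\varepsilon^{-2}$. We first prune the graph by scanning its edges in order of decreasing weight. An edge $(t,i,j)$ is treated as follows.

- If the probabilities of the edges already *selected* at $j$ sum to at least $1$, keep the edge without selecting it.
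- Otherwise, if type $(t,i)$ has fewer than $D$ selected edges, keep the edge and select it.
- Otherwise, delete it.

Define the random variable
$$C_j=\sum_{(t,i,j)\text{ selected}}w_{t,i,j}\bigl(q_{t,i}+\mathbf 1[v_t\text{ has type }i]\bigr).$$
By the scanning order, every kept edge at $j$ that is realized has weight at most $C_j$.

**Lemma 3.1.** *We have $\sum_j\mathbb E[C_j]\le4D\cdot\mathrm{OPT}$. Moreover, some fractional online algorithm $x^*$ uses only kept edges and has value at least $(1-5\varepsilon)\mathrm{OPT}$.*

*Proof.* Let $W$ be the sum of $q_{t,i}w_{t,i,j}$ over the selected edges. The selected edges at any $j$ have total probability at most $2$. Consider the algorithm that picks at most one selected edge of the realized type, each with probability $1/D$, and matches it if possible. The offline endpoint was picked earlier with probability at most $2/D\le1/2$. Hence $\mathrm{OPT}\ge W/(2D)$, while $\sum_j\mathbb E[C_j]=2W$.

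For the second claim, follow the best online algorithm. When it uses a deleted edge, put $1/D$ instead on each of the $D$ selected edges of that type, all of which are at least as heavy. Omit such a fraction at $j$ if at least $1/\varepsilon$ selected edges at $j$ were realized earlier. That event is independent of the current type and has probability at most $2\varepsilon$. The omissions therefore cost at most $2\varepsilon W/D\le4\varepsilon\,\mathrm{OPT}$. Each offline degree is at most $1+\varepsilon$, and we divide by this number. ∎

Let $M=\varepsilon^{-3}$, $R=M^4$ and $N=(2TM)^2$. The algorithm averages $R$ *passes*, each of which is itself an online algorithm. Let $d_j^k$ be the final degree of $j$ in pass $k$. Define $\gamma_j^1=0$, and let $\gamma_j^{k+1}$ be the projection of $\gamma_j^k+M^{-3}(d_j^k-1)$ onto $[0,2]$. The price of $j$ at time $t$ in pass $k$ is
$$\pi_{t,j}^k=\mathbb E[C_j\gamma_j^k\mid\mathcal F_t],$$
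where $\mathcal F_t$ consists of the types and the random bits of all passes up to time $t$.

> **Algorithm 1. Fractional algorithm, at time $t$**
>
> 1. For each pass $k$ and each $j$, compute an estimate $\hat\pi_{t,j}^k\ge0$ of the price.
> 2. In pass $k$, consider the kept edges of $v_t$ whose offline endpoint has degree less than $M$ in that pass. Take one maximizing $w_{t,i,j}-\hat\pi_{t,j}^k$, provided this difference is positive. Let $x_t^k$ be the indicator vector of the choice.
> 3. Let $\bar x_t=\frac1R\sum_kx_t^k$ and output $x_{t,j}=\min\{\bar x_{t,j},\,1-\sum_{t'<t}x_{t',j}\}$.

To estimate a price, draw $N$ continuations of the history from the conditional distribution reweighted by $C_j$. Since $C_j$ is a nonnegative combination of a constant and indicators, we can do this by choosing a term in proportion to its conditional mean and conditioning on its event. Run passes $1,\dots,k-1$ on each continuation, and multiply the average of $\gamma_j^k$ by $\mathbb E[C_j\mid\mathcal F_t]$. The expected absolute error is at most $\mathbb E[C_j]/\sqrt N$. The recursion has depth $R$ and polynomial branching, so it takes polynomial time for fixed $\varepsilon$.

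**Lemma 3.2.** *Algorithm 1 has value at least $(1-25\varepsilon)\mathrm{OPT}$, and its outputs are multiples of $1/R$.*

*Proof.* The second claim is immediate. For the first, compare the choice of pass $k$ at each time with $x_t^*$. Edges of $x^*$ blocked by the degree cap have total weight at most $\sum_jC_j\mathbf 1[d_j^k=M]\le\sum_jC_jd_j^k/M$. Estimation errors cost at most $2T\sum_j\mathbb E[C_j]/\sqrt N=\sum_j\mathbb E[C_j]/M$.

Both $x_t^k$ and $x_t^*$ are determined by $\mathcal F_t$, so in expectation we may replace $\pi_{t,j}^k$ by $C_j\gamma_j^k$. Using $\sum_tx^*_{t,j}\le1$, we get
$$\mathbb E[w\cdot x^k]\ge\mathbb E[w\cdot x^*]+\mathbb E\sum_jC_j\Bigl(\gamma_j^k(d_j^k-1)-\frac{d_j^k+1}M\Bigr).$$
For every $\gamma\in[0,2]$, the update satisfies
$$(\gamma_j^{k+1}-\gamma)^2\le(\gamma_j^k-\gamma)^2+2M^{-3}(\gamma_j^k-\gamma)(d_j^k-1)+M^{-4}.$$
Let $\bar d_j$ be the average of the $d_j^k$. Summing over $k$, with $\gamma\in\{0,2\}$, gives $\frac1R\sum_k\gamma_j^k(d_j^k-1)\ge2(\bar d_j-1)^+-3/M$. Therefore
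$$\mathbb E\Bigl[w\cdot\bar x-\sum_jC_j(\bar d_j-1)^+\Bigr]\ge\mathbb E[w\cdot x^*]-\frac5M\sum_j\mathbb E[C_j]\ge(1-25\varepsilon)\mathrm{OPT}.$$
The truncation in Line 3 loses at most $C_j(\bar d_j-1)^+$ at each $j$. ∎

### 3.2 The Rounding Procedure

Fix a fractional matching, which is revealed online. At the current time $t$, write $x_j=x_{t,j}$, $y_j=\sum_{t'<t}x_{t',j}$ and $y_j'=y_j+x_j$.

**The invariant.** A *pipage process* is a random walk in $[0,1]^B$ that reaches $\{0,1\}^B$ within a bounded number of steps. Each step selects a segment through the current point, possibly using the past and auxiliary randomness. The direction of the segment has at most one positive entry and at most one negative entry. The walk then jumps to an end of the segment, with the probabilities that preserve its mean.

Before time $t$, we store one run, including its segments, of a pipage process started at $(m(y_j))_j$. Its final point has coordinate $1$ at every matched vertex. Initially the run is empty.

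**Plans.** We regard $[0,1]$ as the budget of $v_t$ and divide it among the offline vertices. A *plan* for $j$ consists of a threshold $s\in[\beta,0.523]$ and a density $\rho:[0,1]\to[0,1]$ that is constant on $[0,h]$ and on $(h,1]$. Let $r=\int_\beta^s\rho$, and let $L$ solve
$$L(s)=m(y_j),\qquad L'(\xi)=\rho(\xi)\max\{1,L(\xi)/\xi\}\quad(s\le\xi\le1).\tag{1}$$
The plan is *valid* if

- (P1) $\int_\beta^1\rho=\alpha x_j$;
- (P2) $L(1)+r\le m(y_j')$;
- (P3) $r\le\min\{1-m(y_j'),\,1-s\}\int_0^s\frac{\rho(\xi)}{1-\xi}\,d\xi$.

Under a valid plan, $j$ will receive probability about $\int_s^1\rho$ from the *head* $[s,1]$ and about $r$ from the *tail* $[0,s]$. We defer the proof of the following lemma to Section 4.

**Lemma 3.3.** *If $\sum_jx_j\le1$ and all $y_j'\le1$, then there are valid plans with $\sum_j\rho_j\le1$ everywhere.*

**Configurations.** A *configuration* consists of an input $p\in[0,1]^B$, an output $o\in[0,1]^B$, and a list of *pieces*. Each piece belongs to an offline vertex and has one of the five kinds below. It has a *budget interval* $[c',c]\subseteq[0,1]$ and, unless it is frozen, a *level interval* $[l,l']$. Its *amount* $\mu$ is $c-c'$ for a head piece and $l'-l$ for a tail piece. Dots denote velocities.

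| Kind | Conditions | Motion |
|---|---|---|
| head, frozen | none | $\dot c'=\dot c$ |
| head, swap | $l'\le c$ and $\mu\le l'-l$ | $\dot c'=\dot l,\ \ \dot l'=\dot c$ |
| head, product | $c\le l'$ and $c'l'\ge cl$ | $\dot l'=0,\ \ \dot c'=\dfrac{l\dot c+c\dot l}{l'}$ |
| tail, swap | $l\le c'$ and $\mu\le c-c'$ | $\dot c'=\dot l,\ \ \dot l'=\dot c$ |
| tail, product | $c'\le l$ and $(1-c')(1-l')\ge(1-c)(1-l)$ | $\dot c'=0,\ \ \dot l'=\dfrac{(1-l)\dot c+(1-c)\dot l}{1-c'}$ |

Besides the conditions in the table, we require the following.

- (C1) Along the list, the budget intervals descend and do not overlap.
- (C2) The pieces of $j$ appear in this order: frozen pieces, at most one head swap piece, head product pieces, tail pieces. If $j$ has frozen pieces, it has a head swap piece.
- (C3) The level intervals of $j$ are stacked inside $[p_j,o_j]$ without overlap. From the bottom, the head pieces come first, in *reverse* list order. Attached to the top of the head swap piece is a block whose length $f_j$ is the total amount of the frozen pieces of $j$. The tail pieces follow, in list order.

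A *gap* is the distance between two neighbors in (C1) or (C3). We count the point $1$ as the first member of (C1), and the points $p_j$ and $o_j$ as the first and last members of (C3).

**Moves.** A velocity of $p$ determines all other velocities. Inside a piece we use the table. At a gap, the later member's adjacent endpoint ($c$, $l$ or $o_j$) stays still if the gap is positive. It copies the velocity of its neighbor if the gap is zero.

These rules can be evaluated in list order. Indeed, the number $l$ of a head piece either stays still or equals $p_j$. All other inputs of a piece are constant, equal $p_j$, or come from earlier pieces.

A *move* follows these velocities linearly, forward or backward, and goes no further than the first of the following *events*.

1. A positive gap becomes zero.
2. An amount becomes zero. We delete the piece. If it was a head swap piece with top level $l'$, then the last frozen piece of its vertex, if there is one, becomes a swap piece. Its level interval starts at $l'$ and has length equal to its amount.
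3. A head product piece reaches $c=l'$. It becomes a swap piece, and all earlier head pieces of its vertex are frozen.
4. A tail product piece reaches $c'=l$. It becomes a swap piece.

We apply these rules, deletions first, until none applies. They change neither $p$, nor $o$, nor any amount. Afterwards a move of positive length is possible in both directions. Write $\mu_j$ for the total amount of the pieces of $j$.

To *subdivide* a step of a pipage process, let $p$ walk on the segment of that step. In each direction, find the nearest event or end of the segment. Move to one of these two points, with the probabilities that preserve the mean. Repeat until $p$ reaches an end.

> **Algorithm 2. Rounding procedure, at time $t$**
>
> 1. Turn the plans of Lemma 3.3 into a configuration with $p_j=m(y_j)$ and $o_j=m(y_j')$, using Lemma 3.4 below.
> 2. Replay the stored run. For each step, sample its subdivision conditioned on the recorded endpoint. At the end, $p$ is integral.
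> 3. Append the entry $1-\sum_j\mu_j$ to the vector $(\mu_j)_j$. Round this vector to a unit vector by mean-preserving transfers between two fractional entries. Let $o_j$ move along with $\mu_j$ until it reaches $1$, where it stays. A transfer stops when an entry becomes integral or a moving $o_j$ reaches $1$.
> 4. If $\mu_j=1$, match $v_t$ to $j$.
> 5. Round the remaining coordinates of $o$ one at a time, preserving their means. Store the steps taken by $o$ in Lines 2, 3 and 5 as the new run.

The conditioning in Line 2 is a Doob transform. Parametrize the segment by $[0,1]$ so that the recorded endpoint is $1$. Then multiply the probability of a jump from $u$ to $u'$ by $u'/u$.

### 3.3 The Analysis

**Lemma 3.4.** *The plans of Lemma 3.3 yield a configuration with $p_j=m(y_j)$, $o_j=m(y_j')$ and $\mu_j\ge(1-2\varepsilon)\alpha x_j$. It has $O(n^2+n/\varepsilon)$ pieces.*

*Proof.* Cut $[0,1]$ into cells of length at most $\beta\varepsilon/4$, with cuts at $h$ and at all thresholds. In a cell $[\xi_0,\xi_1]$, reserve for each $j$ a separate subinterval of length $\omega=\rho_j\cdot(\xi_1-\xi_0)$.

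If the cell lies in the head of $j$, create a head piece with budget length $\mu=(1-\varepsilon)\omega$ and level interval $[L(\xi_0),L(\xi_1)]$. Equation (1) gives $l'-l\ge\omega$ and $\ln(l'/l)\ge\omega/\xi_1$. Hence
$$c\Bigl(1-\frac l{l'}\Bigr)\ge\frac{\xi_0\,\omega}{\xi_1+\omega}\ge(1-\varepsilon/2)\,\omega\ge\mu ,$$
which says that $c'l'\ge cl$.

For the tail, let $\kappa=r/\int_0^s\frac{\rho}{1-\xi}$. In each tail cell, create a piece with budget length $\omega$ and amount $\mu=(1-\varepsilon)\kappa\omega/(1-\xi_0)$. These amounts sum to between $(1-2\varepsilon)r$ and $r$. By (P2), we can stack them between $L(1)$ and $m(y_j')$. By (P3), we have $\mu\le\omega$ and $(1-c)\mu\le\omega(1-l')$. The latter inequality says that $(1-c')(1-l')\ge(1-c)(1-l)$.

Omit pieces of amount zero. For each $j$, make its last head piece with $l'\le c$, if any, a swap piece and freeze the earlier ones. Make every tail piece with $l\le c'$ a swap piece. All remaining pieces are product pieces. The bound on $\mu_j$ follows from (P1). ∎

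The next lemma is the reason that the invariant survives an arrival.

**Lemma 3.5.** *Suppose that $p$ moves inside $[0,1]^B$ in a direction with at most one positive and at most one negative entry. Then the direction of $o$ has the same property. Moreover, the move and the subsequent events preserve all requirements of a configuration.*

*Proof.* Draw an arc from each variable to any variable whose velocity it enters. This graph is acyclic, every out-degree is at most one, and all coefficients are nonnegative. Each moving input therefore affects a single path of variables and keeps its sign along that path. If the two paths meet, they continue as one. This proves the claim about $o$.

If both $c$ and $l$ of a product piece move, then the two paths first meet at that piece. Thus $\dot c\,\dot l\le0$ for every product piece. It follows that $cl$ and $(1-c)(1-l)$ stay below their linearizations, so the product inequalities persist. A swap piece keeps $c-l'$ and $c'-l$ constant, so its conditions persist too. They imply both $l'\le c$ and $l\le c'$. The events keep all gaps and amounts nonnegative and protect the other two inequalities in the table.

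We next check that all intervals remain properly oriented and inside $[0,1]$. By continuity, we may assume that all amounts are positive. Going down the list, we obtain $c'\le c\le1$ and $l'\le1$ inductively, as follows.

- For a head swap piece, $l'+f_j\le c+f_j\le1$, because the frozen budget intervals of $j$ lie above $c$.
- For a head product piece, $l'$ is constant. For a tail swap piece, the claims follow from its conditions.
- For a tail product piece, the product inequality gives $l'\le1$ and $\mu\le\frac{1-l}{1-c'}(c-c')\le c-c'$.

All levels are nonnegative, since each is constant or lies above a nonnegative level in its stack. A second pass down the list gives $c'\ge0$.

- For a swap piece, $c'\ge l$. For a frozen piece, $c'$ lies above the budget interval of a swap piece.
- For a tail product piece, $c'$ is constant.
- For a head product piece, $c'\ge cl/l'\ge0$. Here also $\mu\le\frac c{l'}(l'-l)\le l'-l$.

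In particular, the amount of a piece is at most the length of each of its intervals.

Finally, consider the events. In Events 3 and 4, the product inequality becomes exactly the required swap condition. Freezing preserves (C3), because it replaces each level interval by a block that is no longer. In Event 2, the top level of the deleted swap piece is at most its $c$, and so at most the $c'$ of the last frozen piece. That piece therefore satisfies the swap conditions. ∎

**Theorem 1.** *Algorithm 2 outputs a matching that contains each edge $(v_t,j)$ with probability at least $(1-2\varepsilon)\alpha x_{t,j}$. It uses polynomially many elementary operations on real numbers. If all fractions are multiples of a fixed $1/R$, it can be implemented in polynomial time with ratio $(1-3\varepsilon)\alpha$.*

*Proof.* Assume the invariant before time $t$. An unconditioned subdivision reaches each end of its segment with the same probability as the original step. So, after averaging over the stored run, Line 2 has the law of the old process with every step subdivided. In that process $o$ and all $\mu_j$ are martingales, since moves are linear and events do not change them. By Lemma 3.5, $o$ takes pipage steps. The same holds in Lines 3 and 5.

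At the end of Line 2, (C1) and (C3) give
$$\sum_j\mu_j\le1,\qquad p_j+\mu_j\le o_j\le1 .$$
Hence Line 3 is well defined, and it can choose only a vertex with $p_j=0$. Such a vertex is unmatched. Line 3 maintains $\mu_j\le o_j$, so the chosen vertex ends with $o_j=1$. So does every vertex with $p_j=1$. This restores the invariant. Since $\mu_j$ is a martingale, $j$ is chosen with probability equal to the initial value of $\mu_j$, which Lemma 3.4 bounds.

Each piece causes each of Events 2–4 at most once, and each such event opens at most two gaps. Every move ends in an event or completes an old step. An arrival therefore *adds* only $O(n^2+n/\varepsilon)$ steps to the run, which proves the operation count.

For the last claim, omit initial pieces whose amount is below a sufficiently small inverse polynomial. This costs at most $\varepsilon\alpha x_j$ at each $j$. The remaining pieces satisfy the amount and product inequalities in the proof of Lemma 3.4 with inverse polynomial slack. Before assigning kinds, we may thus replace all endpoints, including the values $m(y)$, by nearby dyadic rationals in the same order.

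In every move, also round the nonnegative coefficients in the table to a fixed polynomial number of bits. The total error in each product inequality stays below its initial slack, and the martingale and sign properties remain exact. If input directions are measured in the units inherited from Lines 3 and 5, all velocities now have polynomial bit length. Each event multiplies the common denominator of the stored numbers by an integer of polynomial length. Exact rational arithmetic therefore takes polynomial time. ∎

**Theorem 2.** *For every fixed $\varepsilon>0$, there is a polynomial time online algorithm with expected weight at least $(2\sqrt2-2-\varepsilon)\,\mathrm{OPT}$.*

*Proof.* Feed the output of Algorithm 1 to Algorithm 2. Conditioned on the types and the random bits of Algorithm 1, the fractional matching is fixed, so Theorem 1 applies. By Lemma 3.2, the expected weight is at least $(1-3\varepsilon)(1-25\varepsilon)\alpha\,\mathrm{OPT}$. Rescale $\varepsilon$. ∎

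### 3.4 Tightness of the Analysis

The following version of the examples in [7, 9] shows that the loss of $\alpha$ against fractional online algorithms is unavoidable. First, $n/2$ vertices arrive surely, each adjacent to its own pair of offline vertices with weight $\alpha$. Then, for each of the $\binom n2$ pairs, a vertex adjacent to that pair arrives with probability $\eta/\binom n2$ and has weight $n/\eta$.

A fractional algorithm can put $1/2$ on every early edge and still serve the first late arrival in full. Its value is at least $n(\alpha/2+1-\eta)$. An integral algorithm that matches $un$ early vertices obtains at most
$$n(\alpha u+1-u^2)+O(1)\le n(1+\alpha^2/4)+O(1)=\alpha\, n(1+\alpha/2)+O(1).$$
The ratio of these bounds tends to $\alpha$ as $n\to\infty$ and $\eta\to0$.

## 4 Proof of Lemma 3.3

The natural choice $\rho_j\equiv x_j$ narrowly fails for some vertices with $1/3<x_j<1/2$ and $y_j'$ near $1$. We move their density toward the top of the budget and move that of the other vertices toward the bottom. All numerical evaluations needed in the proof are listed below.

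### 4.1 Choosing the Densities

Let
$$a=\lambda-\tfrac53\approx0.096081,\qquad b=2-\lambda\approx0.237253,\qquad d=-\ln E(1)\approx0.032385,$$
and put $z=3d\approx0.097156$. Note that $a+b=1/3$, and that the two exponentials in the definition of $m$ cross at $1-z$. Define
$$g_0(u)=\min\{bu,\ d-au\},\qquad g(u)=\max\{g_0(u),\ b(u-\tfrac12)\}.$$
The function $g$ is piecewise linear, with breaks at $z$ and at $u^*=z+3b/2\approx0.453035$. It is negative only inside $(1/3,1/2)$, and $-0.012<g(u)\le bu$. Moreover,
$$\ln m(1-u)\le-\lambda u-g(u).\tag{2}$$
For $u\le0.4$ this is an identity. For $u\ge0.4$ it follows from the tangent bounds $\alpha y\le E(y)$ and $\alpha y\le\frac\alpha2e^{2y-1}$.

Add a dummy vertex, which needs no plan, so that $\sum_jx_j=1$. We claim that $\sum_jg(x_j)\ge0$. Let $x_1\ge x_2$ be the two largest fractions and let $Z=1-x_1-x_2$.

- If $Z\le z$, the sum is at least $b(x_1-\frac12)+b(x_2-\frac12)+bZ=0$.
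- If $x_2\le z$, it is at least $b(x_1-\frac12)+b(1-x_1)>0$.
- Otherwise, since $g_0$ is concave and hence subadditive, it is at least $g_0(x_1)+g_0(x_2)+g_0(Z)=3d-a>0$.

Call $j$ *late* if $y_j'>1-z$, and *early* otherwise. The dummy counts as early. If $g(x_j)<0$, set $\tau_j=g(x_j)$ for late $j$ and $\tau_j=0$ for early $j$. By the claim, we can choose $\tau_j\in[0,g(x_j)]$ for the other vertices so that $\sum_j\tau_j=0$. If some $x_j$ exceeds $2/3$, no value $g(x_j)$ is negative and all $\tau_j$ vanish.

Dropping the index, let $\rho=\varphi$ on $(h,1]$ and $\rho=\psi$ on $[0,h]$, where
$$\varphi(1-h)+\psi(h-\beta)=\alpha x,\qquad \varphi\ln\frac1h+\psi\ln\frac h\beta=\lambda x+\tau.\tag{3}$$
Numerically, $\varphi\approx x-0.39187\,\tau$ and $\psi\approx x+7.2598\,\tau$. Both are nonnegative by the bounds on $g$, and each sums to $1$ over the vertices. Condition (P1) holds by (3). It remains to choose thresholds satisfying (P2) and (P3).

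### 4.2 Constant Densities

Consider the density $\rho\equiv x$ and a starting level $L(s)=p$. Define
$$H_s(p,x)=\begin{cases}p+\alpha x,&p\le s,\\ x(\alpha+s)+(1-x)k,&p>s,\end{cases}\qquad\text{where }\ \ell=\frac{\ln(p/s)}{1-x},\quad k=se^{\ell}.$$
If $H_s(p,x)\le1$, then $L(1)+r=H_s(p,x)$. Indeed, for $p\le s$ the solution of (1) is linear. For $p>s$ it equals $p(\xi/s)^x$ until it meets the diagonal at $k$, and is linear afterwards. Here $k\le H_s(p,x)\le1$ because $\alpha+s\ge1$.

The function $H_s$ increases with $p$, and for $p>s$,
$$\partial_xH_s=J(k)\ge\alpha,\qquad J(k):=\alpha+s-k+k\ln(k/s).\tag{4}$$

**Lemma 4.1.** *Fix $y'$, $s$ and $x_0$, and put $y_0=y'-x_0$. Suppose that $\ell_0>0$ is at least the value of $\ell$ at $(\alpha y_0,x_0)$, that $y_0\ell_0<1$, and that*
$$y_0(\ell_0-1+e^{-\ell_0})\le1-e^{-x_0\ell_0}.\tag{5}$$
*Then $H_s(\alpha(y'-x),x)$ is nonincreasing for $x\in[x_0,y']$.*

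*Proof.* Put $y=y'-x$. Once $\alpha y\le s$, the function is constant. Before that, $d\ell/dx=(\ell-1/y)/(1-x)$, so $\ell$ decreases. The derivative of the function is
$$\frac ky\Bigl(y(\ell-1+e^{-\ell})-(1-e^{-x\ell})\Bigr).$$
After division by $\ell$, the first term in the bracket increases with $y$ and $\ell$. The subtracted term increases with $x$ and decreases with $\ell$. Hence (5) keeps the derivative nonpositive. ∎

### 4.3 Early Vertices

Let $Q(s)=(s-\beta)/\ln\frac1{1-s}$.

**Lemma 4.2.** *For each $y'\le1-z$ there is $s\in[h,0.523]$ such that $H_s(m(y'-x),x)\le m(y')$ for all $x\in[0,y']$, and*
$$\min\{1-m(y'),\,1-s\}\ge\max\{Q(s),Q(h)\}.$$

*Proof.* For $y'\le0.63$, take $s=0.523>m(0.63)$. The first claim holds because $m$ has slope at least $\alpha$. The second holds because $Q(h)<Q(s)<0.475$.

For larger $y'$, take $s$ from the row with $y'\in[y_1,y_2]$ below. In each row, $\ell_0$ and $H$ are the values of $\ell$ and $H_s$ at $(E(y_1-x_0),x_0)$. The first four columns are exact and the others are rounded.

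| $y_1$ | $y_2$ | $s$ | $x_0$ | $\ell_0$ | $H$ | $m(y_1)$ | sides of (5) | $Q(s)$ | $1-m(y_2)$ |
|---|---|---|---|---|---|---|---|---|---|
| .630 | .654 | .420 | .050 | .1422 | .52240 | .52254 | .0056, .0071 | .45606 | .45613 |
| .654 | .682 | .370 | .084 | .2677 | .54361 | .54387 | .0187, .0222 | .42946 | .43015 |
| .682 | .717 | .330 | .122 | .3906 | .56952 | .56985 | .0377, .0465 | .39560 | .39592 |
| .717 | .764 | .290 | .157 | .5601 | .60362 | .60408 | .0735, .0842 | .34578 | .34670 |
| .764 | .819 | .255 | .204 | .7547 | .65277 | .65330 | .1259, .1427 | .28341 | .28398 |
| .819 | .867 | .230 | .259 | .9500 | .71482 | .71602 | .1886, .2181 | .22355 | .22435 |
| .867 | $1-z$ | .214 | .307 | 1.1199 | .77448 | .77565 | .2499, .2909 | .17619 | .17660 |

The last two columns prove the second claim, since $s<m(y')$.

We prove the first claim initially at $y'=y_1$. For $x\le x_0$, the inequality $H_s(E(y_1-x),x)\le m(y_1)$ is equivalent to
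$$\ln E(y_1-x)\le x\ln s+(1-x)\ln\frac{m(y_1)-x(\alpha+s)}{1-x}.$$
The left side is affine in $x$ and the right side is concave. The inequality holds at $0$, and at $x_0$ by the table, so it holds between them. Since $m\le E$ on $[0,1-z]$, this covers $x\le x_0$. Every row has $y_1-x_0<0.6$ and $(y_1-x_0)\ell_0<1$, so Lemma 4.1 covers $x\ge x_0$.

Now consider $y'>y_1$. Differentiating the inequality just proved at $x=0$ gives $J(m(y_1))\le\frac53m(y_1)$. The ratio $J(u)/u$ decreases on $[s,1]$, so $m'\ge J(m)$ on $[y_1,1-z]$.

Fix $y$ with $m(y)>s$; the other case again follows from the slope of $m$. The function $H(x)=H_s(m(y),x)$ is at most $m(y+x)$ at $x=\max\{0,y_1-y\}$. By (4), it satisfies $H'=J(k)\le J(H)$ while $H\le1$. Comparing the two differential inequalities gives $H(x)\le m(y+x)$ up to $y+x=1-z$. ∎

Use this threshold for an early vertex. Here $\tau\ge0$, so $\varphi\le x\le\psi$. Since $s\ge h$,
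$$r=\varphi(s-\beta)+(\psi-\varphi)(h-\beta),\qquad \int_0^s\frac\rho{1-\xi}=\varphi\ln\frac1{1-s}+(\psi-\varphi)\ln\frac1{1-h}.$$
Thus (P3) follows from the second claim of Lemma 4.2. By (3), $(\psi-\varphi)(h-\beta)=\alpha(x-\varphi)$. Then (4) gives
$$L(1)+r=H_s(m(y),\varphi)+\alpha(x-\varphi)\le H_s(m(y),x)\le m(y'),$$
which is (P2).

### 4.4 Late Vertices

Write $y'=1-\delta$ with $0\le\delta\le z$, so that $m(y')=e^{-2\delta}$. Choose $s=\beta e^{2.18\delta}<0.2121<h$. Then $r=\psi(s-\beta)$.

Since $\frac1s\ln\frac1{1-s}\ge\frac1\beta\ln\frac1\alpha>1.09$, Bernoulli's inequality gives
$$s-\beta=s(1-e^{-2.18\delta})\le1.09\,s\,(1-e^{-2\delta})\le(1-m(y'))\ln\frac1{1-s}.$$
This proves (P3).

For (P2), first assume $x\le2/3$ and put
$$k=\frac{e^{-2\delta}-r-\varphi}{1-\varphi}\le1 .$$
We check below that $k>h$. The solution of the differential equation in (1) that ends at $m(y')-r$ meets the diagonal at $k$. Its value at $s$ is $k^{1-\varphi}h^\varphi(s/h)^\psi$. Solutions cannot cross, so it suffices that this value be at least $m(y)$. By (2) and (3), this follows from
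$$F:=(1-\varphi)\ln k+(2.18\,\psi+\lambda)\,\delta\ \ge\ \tau-g(x+\delta).\tag{6}$$

The pair $(x,\tau)$ lies in the triangle $P_0P_1P_2$ if $x\le u^*$, and in the triangle $P_2P_3P_4$ otherwise. The vertices, with rounded values at $\delta=z$, are as follows.

| Vertex | $(x,\tau)$ | $\varphi$ | $\psi$ | $k$ | $F$ |
|---|---|---|---|---|---|
| $P_0$ | $(0,0)$ | 0 | 0 | .8234 | $-bz$ exactly |
| $P_1$ | $(z,bz)$ | .08812 | .26450 | .7946 | .0176 |
| $P_2$ | $(u^*,g(u^*))$ | .45740 | .37214 | .6468 | .0136 |
| $P_3$ | $(2/3,0)$ | .66667 | .66667 | .3893 | $-.0020$ |
| $P_4$ | $(2/3,b/6)$ | .65117 | .95373 | .3831 | .0386 |

The conditions $k>h$ and $\varphi\ge\beta\psi\ge0$ are linear in $(x,\tau)$ and hold at these vertices. Since $k$ decreases with $\delta$, they hold on both triangles for all $\delta\in[0,z]$.

For fixed $\delta$, the function $F$ is concave in $(x,\tau)$, because its first term is the perspective of a logarithm. For fixed $(x,\tau)$, it is concave in $\delta$, because
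$$\ln\bigl((1-\varphi)k\bigr)=-2\delta+\ln\bigl(1-(\varphi-\beta\psi)e^{2\delta}-\beta\psi e^{4.18\delta}\bigr).$$
Also, $F=0$ at $\delta=0$.

On the first triangle we show that $F-\tau+g_0(x+\delta)\ge0$. This function has the same two concavity properties, so it suffices to check the three vertices at $\delta\in\{0,z\}$. At $\delta=0$ it vanishes at all three. At $\delta=z$ it vanishes at $P_0$. At $P_1$ and $P_2$ it equals $F-az$, which is positive since $az<0.0094$.

On the second triangle, $\tau\le b(x-\frac12)$, so the right side of (6) is at most $-b\delta$. The function $F+b\delta$ vanishes at $\delta=0$. At $\delta=z$ it is positive at all three vertices, since $bz>0.023$. Concavity again gives (6).

Finally, let $x>2/3$, so that $\tau=0$. The case $(x,\tau)=(2/3,0)$ above shows that $H_s(m(y'-\frac23),\frac23)\le m(y')$. Apply Lemma 4.1 with $x_0=2/3$ and $\ell_0=2$. Its hypotheses hold because $y_0\le1/3$, $\ell\le3\ln\frac\alpha{3\beta}<2$, and $(1+e^{-2})/3<1-e^{-4/3}$. This gives (P2) for all $x>2/3$ and completes the proof of Lemma 3.3. ∎
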